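# The large-period limit of discrete wave turbulence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stochastic averaging replaces a weakly nonlinear conservative system by a resonant effective equation. For the damped/driven cubic NLS on the square torus of period $L$, in dimension $d\ge3$, we find the limit $L\to\infty$ of the exact solutions of this equation at the critical scaling. The Fourier modes become independent Gaussian processes whose covariances solve Kraichnan's direct-interaction equations. This holds for any coupling strength, on the whole lifespan of the limiting system. It also holds before averaging, and for the Hamiltonian NLS with nonlinearity of any strength $\alpha\le L^{-1-\eta}$. As consequences we prove one conjecture of Dymov, Kuksin, Maiocchi and Vlăduţ and disprove another.

## 1. Introduction

### 1.1 The problem

Huang and Kuksin [HK] prove that a small stochastic perturbation of a linear conservative system converges to an effective equation containing only the resonant interactions. Their method comes from work on the stochastic NLS [KM1, HKM], where averaging is the first half of a proposed derivation of wave turbulence [KM2]. The second half is to determine what the effective equation does as the period tends to infinity. That is the subject of this paper.

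Let $d\ge3$, $L\ge2$ and $\Lambda=L^{-1}\mathbb Z^d$. On $\mathbb R^d/L\mathbb Z^d$ consider
$$\partial_\tau\psi+i\Delta\psi-i\alpha(|\psi|^2-2\|\psi\|^2)\psi=-\nu\gamma(D)\psi+\sqrt\nu\,L^{-d/2}\sum_{k\in\Lambda}b_k\dot\beta_ke^{2\pi ik\cdot x}.\tag{1.1}$$
Here $\Delta=(2\pi)^{-2}\sum\partial_j^2$, and $\|\psi\|^2$ is the mean of $|\psi|^2$. The $\beta_k$ are independent complex Brownian motions with $\mathbb E|\beta_k(t)|^2=2t$. Put
$$\alpha=\varepsilon\nu L,\qquad t=\nu\tau,\qquad \psi=L^{-d/2}\sum_k a_ke^{i|k|^2\tau+2\pi ik\cdot x}.$$
The *critical scaling* is the one in which $\varepsilon>0$ is fixed. With new Brownian motions and Gaussian initial data, (1.1) becomes
$$da_k=\big[-\gamma_ka_k+i\varepsilon\mathcal N_t(a,a,a)_k\big]dt+b_k\,d\beta_k,\qquad a_k(0)=h_k\xi_k,\tag{1.2}$$
$$\mathcal N_t(f,f',f'')_k=L^{1-d}\Big(\sum_{x,y\in\Lambda\setminus0}e^{-2it\,x\cdot y/\nu}f_{k+x}f'_{k+y}\overline{f''_{k+x+y}}-f_kf'_k\overline{f''_k}\Big).$$
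The $\xi_k$ are independent standard complex Gaussians, independent of the noise. We allow $\nu=0$, which means that only the terms with $x\cdot y=0$ are kept. Then (1.2) is the effective equation, also called the equation of discrete turbulence.

We assume that $h,b,\gamma$ are real continuous functions on $\mathbb R^d$, that $|h_k|+|b_k|\lesssim\langle k\rangle^{-3d}$, and that one of the following holds:

* **(D)** $\gamma_k\ge c\langle k\rangle^c$ for some $c>0$ (the damped/driven case);
* **(H)** $\gamma=b=0$ (the Hamiltonian case).

Equation (1.2) is locally well posed in $\ell^1(\Lambda)$. After an explosion, if there is one, we set $a=0$. The nonlinearity conserves the $\ell^2$ norm, so Itô's formula gives, on bounded time intervals,
$$\mathbb E\|a(t)\|_{\ell^2}^4\lesssim L^{2d}.\tag{1.3}$$
Any other continuation satisfying (1.3) gives the same results.

### 1.2 Previous results

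For fixed $L$ and sufficiently strong damping, the limit $\nu\to0$ was justified in [KM1, HKM].

Dymov, Kuksin, Maiocchi and Vlăduţ [DKMV] studied case (D) with $\nu=0$, $h=0$, smooth $\gamma\ge1$ and Schwartz $b$. They identified the critical scaling and considered the *quasisolution* $\mathcal A$, the second-order Taylor polynomial of $a$ in $\varepsilon$. They proved that for small $\varepsilon$ and large $L$, the spectrum $\mathbb E|\mathcal A_k|^2$ is $\varepsilon^3$-close to the solution of a kinetic equation
$$\dot{\mathfrak z}_k=-2\gamma_k\mathfrak z_k+2b_k^2+4\mathfrak c_d\varepsilon^2\!\int\!\big(Z^4\mathfrak z_1\mathfrak z_2\mathfrak z_3+Z^3\mathfrak z_1\mathfrak z_2\mathfrak z_k-Z^2\mathfrak z_1\mathfrak z_3\mathfrak z_k-Z^1\mathfrak z_2\mathfrak z_3\mathfrak z_k\big)d\mu\tag{1.4}$$
with $\mathfrak z(0)=0$. The indices $1,2,3$ stand for $k_1=k+x$, $k_2=k+y$, $k_3=k+x+y$. The measure $\mu$ is $(|x|^2+|y|^2)^{-1/2}$ times surface measure on $\{x\cdot y=0\}$, and $\mathfrak c_d=\zeta(d-1)/\zeta(d)$. The kernels $Z^j(t)\in[0,1]$ tend to $(\gamma_1+\gamma_2+\gamma_3+\gamma_k)^{-1}$ as $t\to\infty$.

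In the paragraph "What next?" of [DKMV] they conjecture that:

1. the exact solution is $\varepsilon^3$-close to $\mathcal A$, uniformly in $L\ge2$ and $t\le T$;
2. its energy spectrum converges, as $L\to\infty$, to the solution of (1.4).

Dymov [Dy] proved the kinetic approximation for exact solutions under a subcritical scaling. Grande and Hani [GH] treated (1.1) in the regime where quasi-resonances dominate, also subcritically.

In case (H), Deng and Hani [DH1, DH2, DH3] derived the wave kinetic equation, on its whole lifespan, for $\alpha=L^{-\kappa}$ with $0<\kappa<1$. They explain in [DH2] why that description cannot hold on the square torus for $\kappa>1$. For very weak nonlinearity and coherent, non-random data, the limit is the continuous resonant equation [FGH, BGHS]. I know of no limit theorem for random data with $\kappa>1$ on the time scale on which the spectrum changes.

### 1.3 New results

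For functions on $\mathbb R^d$ put
$$Q(f,f',f'')_k=2\mathfrak c_d\int f_{k+x}f'_{k+y}f''_{k+x+y}\,d\mu(x,y).$$
The unknowns of the limiting system are a response $G_k(t,s)$, vanishing for $t<s$, and a covariance $C_k(t,s)$. For each $k$ we compose kernels in the time variables, and $\top$ denotes transposition. Let
$$G^0_k(t,s)=e^{-\gamma_k(t-s)}1_{t\ge s},\qquad F^0_k=h_k^2\,\delta_0\otimes\delta_0+2b_k^2\,\delta(s-s').$$
The linear solution has covariance $G^0F^0G^{0\top}$. The *direct-interaction system* is
$$\begin{aligned}G&=G^0+G^0\Sigma G,&\quad \Sigma&=\varepsilon^2\big[Q(C,C,G)-2Q(G,C,C)\big],\\ C&=G(F^0+\Phi)G^\top,&\quad \Phi&=\varepsilon^2Q(C,C,C),\end{aligned}\tag{1.5}$$
where $Q$ acts on $k$ at fixed $(t,s)$.

Put $w_k=\langle k\rangle^{-6d}$. By a solution on $[0,T]$ we mean one for which $G$ is bounded and continuous on $\{s\le t\}\times\mathbb R^d$, and $C$ is continuous with $|C_k|\lesssim w_k$. We show in Section 3 that there is a unique solution up to a maximal time $T_*>0$, and that $T_*=\infty$ in case (D) if $\varepsilon$ is small.

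**Theorem 1.** *Assume (D) or (H). Fix $\varepsilon>0$, $\eta>0$ and $T<T_*$. The following hold as $L\to\infty$, uniformly in $0\le\nu\le L^{-2-\eta}$.*

*(i) The solution of (1.2) exists on $[0,T]$ with probability $1-O(L^{-A})$, for every $A$.*

*(ii) We have*
$$\sup_{k\in\Lambda}\ \sup_{t,t'\le T}\big|\mathbb E\,a_k(t)\overline{a_k(t')}-C_k(t,t')\big|\to0 .$$

*(iii) Let $k^1_L,\dots,k^J_L\in\Lambda$ be distinct, with $k^j_L\to k^j$. Then the processes $a_{k^j_L}$ converge jointly, in finite-dimensional distributions, to independent centred circular Gaussian processes with covariances $C_{k^j}$.*

In particular, the original and effective equations have the same limiting statistics under the sole condition $\nu\le L^{-2-\eta}$. Note that $L^{-2}$ is the spacing of the linear frequencies.

In case (H), take $\varepsilon=1$. The term $2\|\psi\|^2$ only changes a global phase, so the theorem gives the energy spectrum of the ordinary cubic NLS for every $\alpha\le L^{-1-\eta}$. The spectrum evolves on the time scale $L/\alpha$, which is much shorter than the kinetic time $\alpha^{-2}$.

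**Corollary 2.** *In the setting of [DKMV] with $d\ge3$, conjecture 1 is true and conjecture 2 is false. More precisely:*

*(a) For every $T$ and all sufficiently small $\varepsilon$, we have $\|a_k(t)-\mathcal A_k(t)\|_{L^2(\Omega)}\le K_T\varepsilon^3$ for all $L\ge2$, $k\in\Lambda$ and $t\le T$.*

*(b) Suppose that $\{b\ne0\}$ is the open unit ball and $\sqrt2<|k|<\sqrt3$. Then for every sufficiently large $t$,*
$$\lim_{\varepsilon\to0}\varepsilon^{-4}\big(C_k(t,t)-\mathfrak z_k(t)\big)>0 .$$

We do not treat $d=2$, the borderline $\nu\asymp L^{-2}$, or stationary measures. We do not know whether $T_*$ can be finite.

### 1.4 Method and credit

Systems of the form (1.5) were introduced by Kraichnan [Kr] as a closure, and he argued that they are exact for models with random couplings. See [DELRV] for resonant systems with random couplings. Here the couplings are deterministic, and lattice-point estimates take the place of their randomness.

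The proof has three main parts.

* We resum the leading diagrams at finite $L$, as in Wyld's formal expansion [Wy]. The remaining diagrams are controlled by a rigidity estimate (Section 5). The idea of such an estimate, and of proving it by deleting bridges and splitting vertices, is due to Deng and Hani [DH1, DH2]. The version needed here is proved in full.
* To reach $T_*$, we expand along an analytic family of time-dependent couplings instead of in $\varepsilon$. The conformal map is borrowed from Barvinok's interpolation method [Ba]. No iteration over time steps is needed.
* We bound the linearized flow by differentiating the same expansion with respect to one extra Gaussian variable. This avoids a second diagram analysis.

Throughout, $T<T_*$ is fixed and $L$ is large. Constants $K,c$ and implied constants may depend on the data, $\varepsilon$, $\eta$ and $T$, but not on $L$ or $\nu$.

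## 2. Lattice points

A *cube* is an axis-parallel cube of bounded side in an arbitrary position. For $x\in\Lambda\setminus0$, let $\operatorname{ht}(x)$ be the length of the primitive integer vector parallel to $x$. Call $x$ *special* if $\operatorname{ht}(x)\le L^{1/d}$.

**Lemma 3.** *Let $B,B'$ be cubes and $m\in\mathbb Z$. Let $P$ be the set of pairs of nonzero vectors $x\in B\cap\Lambda$, $y\in B'\cap\Lambda$ with $L^2x\cdot y=m$. The following bounds are uniform in $B,B',m$.*

*(a) $B$ contains $O(L^{d-1-1/d})$ special vectors.*

*(b) $\#P=O(L^{2d-2})$.*

*(c) If one of $x,\,y,\,x+y,\,x-y$ is prescribed, there remain $O(L^{d-1})$ pairs. Only $O(L^{d-1-1/d})$ of them have neither $x$ nor $y$ special.*

*(d) If $m=0$ and $\operatorname{dist}(0,B')\ge D$, then $\#P=o(L^{2d-2})$ as $\min(L,D)\to\infty$.*

*Proof.* A primitive direction $p$ with $|p|\le L$ accounts for $O(L/|p|)$ points of $B\cap\Lambda$. Summing over $|p|\le L^{1/d}$ gives $O(L^{2-1/d})$, which proves (a).

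For fixed $x\neq0$, the number of $y$ is
$$O\big(L^{d-1}/\operatorname{ht}(x)+L^{d-2}\big).\tag{2.1}$$
Indeed, the points $Ly$ lie in a coset of a $(d-1)$-dimensional lattice of covolume $\operatorname{ht}(x)$. If they do not affinely span its hyperplane, there are $O(L^{d-2})$ of them. Otherwise, triangulate their convex hull using all of them as vertices. The number of simplices is at least the number of points minus $d-1$. Each simplex has volume at least $\operatorname{ht}(x)/(d-1)!$, and the hull has volume $O(L^{d-1})$. This proves (2.1).

Let $E\subset B\cap\Lambda\setminus0$ and $1\le M\le L$. Separating the $x$ with $\operatorname{ht}(x)\le L/M$, we see that the sum of (2.1) over $E$ is
$$\lesssim ML^{d-2}\#E+L^d\sum_{0<|p|\le L/M}|p|^{-2}\lesssim ML^{d-2}\#E+M^{2-d}L^{2d-2}.\tag{2.2}$$
Taking $M=1$ proves (b).

If $x$ or $y$ is prescribed, (c) follows from (2.1). If $x\pm y$ is prescribed, then $x$ lies on a sphere. Fix $d-2$ coordinates. By Jarník's theorem [Ja], a circle has $O(L^{2/3})$ integer points in a square of side $O(L)$. This gives $O(L^{d-4/3})$ pairs, which suffices.

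For (d), subtract for each $y$ one solution $x$ from all the solutions. The differences are bounded and orthogonal to $y$. Zero differences contribute $O(L^d)$. The nonzero ones lie in a fixed slab of width $O(1/D)$. Apply (2.2) with $\#E\lesssim L^d(D^{-1}+L^{-1})$, and let $M\to\infty$ slowly. ∎

Define
$$Q_L(f,f',f'')_k=2L^{2-2d}\sum_{x,y\in\Lambda\setminus0,\ x\cdot y=0}f_{k+x}f'_{k+y}f''_{k+x+y}.$$
We use the following consequence of Heath-Brown's circle method [HB]; see [DKMV, Theorem B] and [BGHS]:
$$L^{2-2d}\sum_{x,y\in\Lambda\setminus0,\ x\cdot y=0}\phi(x,y)\to\mathfrak c_d\int\phi\,d\mu\qquad\text{for }\phi\in C_c^\infty(\mathbb R^{2d}).\tag{2.3}$$
The measures are positive, so (2.3) extends to $C_c(\mathbb R^{2d})$.

**Lemma 4.** *We have*
$$W_L:=Q_L(1,w,w)+Q_L(w,w,1)\lesssim1,\qquad Q_L(w,w,w)\lesssim w,$$
*and likewise for $Q$. Let $f,f',f''$ range over a locally equicontinuous family with $|f|\le1$ and $|f'|,|f''|\le w$. Then $(Q_L-Q)(f,f',f'')$ and $(Q_L-Q)(f',f'',f)$ tend to zero, uniformly in $k$ and over the family. If also $|f|\le w$, so does $w^{-1}(Q_L-Q)(f,f',f'')$.*

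*Proof.* Localize the two momenta that carry a weight to unit cubes, apply Lemma 3(b), and sum over the cubes. This gives $W_L\lesssim1$, with uniformly small tails. Lemma 3(d) and dominated convergence give $W_L(k)\to0$ as $\min(L,|k|)\to\infty$. Since $\max|k_j|\ge|k|/3$, we have $Q_L(w,w,w)\lesssim wW_L$. By (2.3), these bounds pass to $Q$. They give the convergence statements for large $k$. For bounded $k$, use (2.3), equicontinuity and the tail bound. ∎

## 3. The direct-interaction system with complex couplings

For $Y=(G,C)$ put
$$|Y|_\tau=\sup_{k;\ t,s\le\tau}\big(|G_k(t,s)|+|C_k(t,s)|/w_k\big).$$
Write (1.5) as $Y=\Psi(Y)$, where
$$\Psi(Y)=\big(\tilde G,\ \tilde G(F^0+\Phi)\tilde G^\top\big),\qquad \tilde G=G^0+G^0\Sigma G .$$
By Lemma 4, on bounded sets,
$$|\Psi(Y)-\Psi(Y')|_\tau\le K\int_0^\tau|Y-Y'|_s\,ds.\tag{3.1}$$
The map $\Psi$ preserves continuity, by dominated convergence. This gives local existence and uniqueness.

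In case (D), insert the weight $e^{\gamma_*|t-s|/2}$, with $\gamma_*=\inf\gamma$, into $|\cdot|_\infty$. Then $\Sigma$ and $\Phi$ decay at the rate $3\gamma_*/2$. Hence $\Psi-\Psi(0)$ has size and Lipschitz constant $O(\varepsilon^2)$ on bounded sets, and $T_*=\infty$ for small $\varepsilon$.

We need a lattice version with two bounded complex couplings $e_1(t),e_2(t)$. We also allow a *kick of size* $\sigma$ at a mode $k_0$ and a time $s_0$. This means that $F^0$ is replaced by
$$F_k=F^0_k+\sigma^2w_k1_{k=k_0}\,\delta_{s_0}\otimes\delta_{s_0}.$$
Without a kick, $F=F^0$. For $i,j\in\{1,2\}$ and $k\in\Lambda$ the system is
$$\begin{aligned}G^i&=G^0+G^0\Sigma^iG^i,\qquad C^{ij}=G^i(F+\Phi^{ij})G^{j\top},\\ \Sigma^i(t,s)&=e_i(t)e_i(s)\big[Q_L(C^{ii},C^{ii},G^i)-2Q_L(G^i,C^{ii},C^{ii})\big],\\ \Phi^{ij}(t,s)&=e_i(t)e_j(s)\,Q_L(C^{ij},C^{ij},C^{ij}).\end{aligned}\tag{3.2}$$

**Lemma 5.** *There are $R>1$, $\sigma>0$ and a finite sum $e(z,t)=\sum_j\phi_j(z)1_{[0,t_j]}(t)$ with the following properties.*

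*The $\phi_j$ are holomorphic near $\{|z|\le R\}$ and real on the real axis, and $e(0,\cdot)=0$, $e(1,\cdot)=\varepsilon$.*

*Let $L$ be large and $|z_1|,|z_2|\le R$. With or without a kick of size $\sigma$, system (3.2) with $e_i=e(z_i,\cdot)$ has a solution that is holomorphic in $(z_1,z_2)$ and satisfies $|G^i|\le K$ and $|C^{ij}|\le Kw$. The bounds are uniform in the kick. Without a kick, $C^{12}-C\to0$ uniformly at $z_1=z_2=1$.*

*If $\varepsilon\le\varepsilon_T$, for some $\varepsilon_T>0$, one can take $e=\varepsilon z$ and $R=2$, with constants independent of $\varepsilon$.*

*Proof.* For $0<\theta\le1$ put $e^\theta=\varepsilon1_{[0,\theta T]}$, and put $e^0=0$. With $e_i=e^{\theta_i}$, no kick, and $Q$ in place of $Q_L$, system (3.2) has an explicit solution $Y^*$. To obtain it, take $\Sigma,\Phi$ from (1.5), set
$$\Sigma^i=1_{t\le\theta_iT}\,\Sigma,\qquad\Phi^{ij}=1_{t\le\theta_iT}1_{s\le\theta_jT}\,\Phi,$$
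and define $G^i,C^{ij}$ by the first line of (3.2). By causality, $G^i=G$ for $t\le\theta_iT$, and $C^{ij}=C$ on $[0,\theta_iT]\times[0,\theta_jT]$. So the other two lines hold almost everywhere, which is all that matters. The norm $|Y^*|_T$ is bounded uniformly in $\theta_1,\theta_2$.

Let $\Psi_L$ be the analogue of $\Psi$ for (3.2), with $\|e_i\|_\infty<\varepsilon+1$. It satisfies (3.1). By Lemma 4,
$$|\Psi_L(Y^*)-Y^*|_T\lesssim\sum_i\|e_i-e^{\theta_i}\|_{L^1}+\sigma^2+o(1)\qquad(L\to\infty).\tag{3.3}$$
By (3.1), $\Psi_L$ is a $\frac12$-contraction near $Y^*$ in the norm $\sup_\tau e^{-2K\tau}|\cdot|_\tau$. So if the right side of (3.3) is below a fixed threshold, there is a fixed point whose distance from $Y^*$ is at most a constant times that right side. It is holomorphic in $(e_1,e_2)\in L^\infty\times L^\infty$, being a uniform limit of polynomial iterates. Bounded solutions are unique by (3.1), so the fixed point does not depend on the choice of $\theta_i$.

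It remains to find $e(z)$ with values in a prescribed small $L^1$-neighbourhood of the path $\{e^\theta\}$. The path is continuous in $L^1$, so its Bernstein polynomial $P(\theta)$ of high degree approximates it uniformly. We have $P(0)=0$, $P(1)=\varepsilon$, and $0\le P\le\varepsilon$ on $[0,1]$. The required bounds persist for complex $\theta$ within distance $2\beta$ of $[0,1]$, if $\beta>0$ is small. The function
$$\phi(z)=-\beta\log\big(1-(1-e^{-1/\beta})z\big)$$
fixes $0$ and $1$. It maps the disc of radius
$$R=\frac{1-\frac12e^{-1/\beta}}{1-e^{-1/\beta}}>1$$
into that neighbourhood of $[0,1]$. Take $e=P\circ\phi$.

The convergence at $z_1=z_2=1$ follows from (3.3) with $\theta_i=1$. For the last assertion use $\theta_i=0$. ∎

## 4. Diagrams

Let $a^{(0)}$ solve (1.2) with $\varepsilon=0$. If there is a kick, add $\sigma w_{k_0}^{1/2}\,\xi\,G^0_{k_0}(t,s_0)$ to its mode $k_0$, where $\xi$ is a new independent standard complex Gaussian. In both cases $a^{(0)}$ has covariance $G^0FG^{0\top}$. Integration by parts bounds each stochastic convolution by $2|b_k|\sup|\beta_k|$. Hence
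$$\Big\|\sup_{t\le T}\sum_k\langle k\rangle^d|a_k^{(0)}(t)|\Big\|_{L^p(\Omega)}\lesssim_pL^d\qquad(p<\infty).\tag{4.1}$$

Define a formal series $a(z)=\sum z^na^{(n)}$ by
$$a(z)=a^{(0)}+iG^0\big[e(z)\,\mathcal N(a(z),a(z),a(z))\big],\tag{4.2}$$
where $z$ is treated as real under conjugation. Since $e(0)=0$, this is a recursion, and $a^{(n)}$ is a polynomial of degree at most $2n+1$ in $a^{(0)}$. Put $N=\lceil(\log L)^2\rceil$.

**Proposition 6.** *For $n_1,n_2\le N$, the expectation $\mathbb E\,a^{(n_1)}_k(t)\overline{a^{(n_2)}_k(t')}$ is the coefficient of $z_1^{n_1}z_2^{n_2}$ in $C^{12}_k(t,t')+H_k(t,t')$, where $H$ is holomorphic for $|z_i|\le R$ and*
$$|H_k|\lesssim L^{-c}\langle k\rangle^{1-5d}.$$
*Consequently, by Cauchy's estimate, with or without a kick,*
$$\|a_k^{(n)}(t)\|_{L^2(\Omega)}\lesssim R^{-n}\langle k\rangle^{-2d-1}\qquad(n\le N).\tag{4.3}$$

The proof occupies the rest of this section and the next two.

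### The expansion

Iterate (4.2) and apply Wick's formula. The result is a sum over *diagrams*, defined as follows.

Two ternary trees hang from two external slots, which have signs $+,-$ and times $t,t'$. Each vertex has an output and three input slots. It has the sign of the slot into which its output is plugged. Its slots 1 and 2 have the same sign as the vertex, and slot 3 has the opposite sign. A line from an output to a slot is a *$G$-line*. The remaining slots are paired by *$C$-lines*, each joining slots of opposite signs. Each tree has an odd number of leaves, so the diagram is connected.

An *assignment* gives each line a momentum in $\Lambda$, the external lines having momentum $k$. At each vertex $v$, the output and the three slots must carry momenta of the form $k',\,k'+x,\,k'+y,\,k'+x+y$. Put $m_v=L^2x\cdot y\in\mathbb Z$. As part of the diagram, each vertex has one of three types, which restricts the assignments:

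* *resonant*: $x,y\neq0$ and $m_v=0$;
* *nonresonant*: $m_v\ne0$ (this type is absent if $\nu=0$);
* *diagonal*: $x=y=0$.

Call the $+$ slots and the outputs of $-$ vertices incoming, and the other half-edges outgoing. This orients every line. Each vertex has two incoming and two outgoing half-edges, and momentum is conserved at it.

Put $\lambda=2/(\nu L^2)\ge L^\eta$; if $\nu=0$, put $\lambda=L^\eta$. A vertex of sign $\pm$ in tree $j$ carries the factor
$$\pm iL^{1-d}\,e(z_j,t_v)\,e^{\mp i\lambda m_vt_v},$$
with an extra minus sign if it is diagonal. A $G$-line carries $G^0$, and a $C$-line carries $G^0FG^{0\top}$. The *amplitude* is the product of these factors, integrated over the $t_v\in[0,T]$ and summed over assignments.

### Resummation

A *melon* is a pair of resonant vertices joined by three lines. Its two outer lines carry the same momentum. To contract the melon is to erase it and merge these two lines, which gives another diagram.

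Distinct melons are disjoint, and contracting one leaves the others melons. So contractions commute, and every diagram reduces to a unique melon-free diagram, its *skeleton*, on a uniquely determined subset of its vertices. The diagrams with skeleton $S$ are therefore obtained, once each, by replacing every line of $S$ by a *melonic line*, meaning a piece that contracts to a single line of the same kind.

The $G$-lines form a forest, so there are two kinds of melon.

* The three inner lines are $C$-lines. There are two pairings, each with coefficient $i(-i)=1$. This gives $\Phi^{ij}$ in (3.2).
* One inner line is a $G$-line, so both vertices belong to the same tree. For each slot that it can enter there are two pairings. The coefficient is $-1$ for slots 1 and 2, and $+1$ for slot 3. This gives $\Sigma^i$.

These coefficients do not change when all signs are reversed.

A melonic $G$-line is a chain of bare $G$-lines separated by melons of the second kind, whose inner lines are melonic. A melonic $C$-line consists of two melonic $G$-lines attached either to $F$ or to a melon of the first kind with melonic inner lines. Thus the formal sums over melonic lines satisfy (3.2). Since $e(0)=0$, that system determines all Taylor coefficients recursively. So these sums are the Taylor series of the functions in Lemma 5.

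Let $A_S(z_1,z_2)$ be the amplitude of the skeleton $S$ when its lines carry $G^i$ and $C^{ij}$. The skeleton without vertices gives $C^{12}$. A skeleton with $n$ vertices vanishes to order $n$ at $z=0$. The identity in Proposition 6 therefore holds with
$$H=\sum_{S:\ 1\le n\le2N}A_S .\tag{4.4}$$
It remains to bound this sum. The bounds below give uniform absolute convergence, and hence also holomorphy.

## 5. Rigidity

Number the vertices of $S$ by $1,\dots,n$. Call a line *long* if it joins two vertices whose numbers differ by more than 3. Let $\ell(S)$ be the least number of long lines over all numberings.

**Proposition 7.** *Let $S$ be a skeleton with $n\ge1$ vertices, $q$ of them nonresonant. Fix $k$, the integers $m_v$, and a unit cube for the momentum of each line. Then the number of assignments is at most*
$$K^nL^{(d-1)n-(g-q)_+/d},\qquad g=\max(1,c\,\ell(S)).$$

*Proof.* Divide the assignments into at most $3^n$ classes, by recording at each non-diagonal vertex whether $x$ is special, only $y$ is special, or neither is. Call the vertex *special* in the first two cases and *generic* in the third. Fix a nonempty class. We shall define integers $r,s\ge0$ such that
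$$\#\text{class}\le K^nL^{(d-1)n-(r+s)/d},\qquad r+s+q\ge1,\qquad\ell(S)\lesssim r+s+q.\tag{5.1}$$
This implies the proposition. Merge the two external slots into a *root* of degree 2.

**1. Splitting.** To split a vertex is to erase it and join its incoming half-edges to its outgoing ones in two pairs, leaving a *mark* at each junction.

First split all diagonal vertices along a directed Euler circuit. The graph stays connected, and momentum does not jump at these marks.

A vertex with special $x$ is to be split into the pairs (output, slot 1) and (slot 2, slot 3), so that momentum jumps by $\pm x$ at the marks. The rule for special $y$ is symmetric. Split special vertices one at a time, for as long as one of them can be split without disconnecting the graph. A circle without vertices counts as a component.

Let $s$ be the total number of split vertices. The resulting graph $S'$ has $2s$ marks and $n'=n-s$ vertices besides the root. By Lemma 3(a), the jumps can be chosen in at most $K^sL^{(d-1-1/d)s}$ ways. Fix them, and forget all other constraints at the split vertices. The momentum at one end of a line of $S'$ now determines the momenta along the whole line. If $n'=0$, then (5.1) holds with $r=0$. Assume $n'\ge1$.

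Splitting a remaining special vertex $v$ would disconnect $S'$. Call the part not containing the root the *lobe* of $v$. It meets the rest of $S'$ only at $v$. Within the lobe, $v$ has degree 2 and all other vertices have degree 4. All degrees being even, the lobe has no bridge. For the same reason $S'$ has no bridge.

**2. Exploration.** A *piece* is a connected bridgeless subgraph with at least one line; loops are allowed. A vertex of a piece is *deficient* if its degree in the piece is less than 4.

A *$j$-step* on a piece $P$ removes a vertex $v$ of degree $j\in\{2,3\}$ and then deletes all bridges of $P-v$. If $v$ has a loop, then $P$ is that loop and nothing remains. Otherwise $P-v$ is connected, and its bridges join its 2-edge-connected components into a tree. Each of these components is either a single vertex without lines, which we call *dead*, or a new piece, which we call a *child* of $P$. Let $U$ consist of $v$ and the dead vertices.

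Let $o$ be the number of lines of $P$ leaving a component. Then $o\ge2$, and counting the edges of the tree gives
$$\sum_{\text{components}}(o-2)=j-2.\tag{5.2}$$
In particular, when a child is created, between one and three of its vertices drop in degree. A $j$-step lowers the total cycle rank by $j-1$.

Begin with a 2-step at the root of $S'$. It creates no dead vertex, by (5.2). Call a vertex of degree 3 *paired* if at least two lines join it to another vertex of degree 3. That vertex is its *partner*, and it is unique. On each later piece choose $v$ by the first applicable rule:

1. a vertex of degree 2;
2. an unpaired vertex of degree 3;
3. a vertex whose degree dropped when the piece was created.

Continue until no piece is left. In a 2-step, all vertices of $U$ have degree 2, by (5.2). In a 3-step there is no vertex of degree 2, so (5.2) gives $|U|\le2$.

Consider a special vertex $v$. While it has degree 4, no vertex of its lobe is chosen, and the lobe stays inside one piece. Its degree cannot become 3, because its one line outside the lobe would then be a bridge. When its degree becomes 2, the piece is exactly the lobe. Then $v$ is the only deficient vertex, and the step on this piece has $U=\{v\}$. Call this a *special step*. All other steps after the first are at generic vertices. Let $r$ be the number of generic 2-steps.

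**3. Counting assignments.** We reveal the momentum of each line when it is deleted. The lines at the root are known. The momentum of a bridge is determined by summing the conservation laws on one side of it. By Lemma 3, the number of choices is

* $O(L^{2d-2})$ at a 3-step,
* $O(L^{d-1})$ at a special step,
* $O(L^{d-1-1/d})$ at a generic 2-step.

The cycle rank of $S'$ is $n'+1$. So, summing over the steps after the first,
$$\sum(j-1)=n'=\sum|U|.\tag{5.3}$$
This proves the first claim in (5.1).

**4. Most steps are ordinary.** A vertex removed in a generic 2-step acquired degree 2 when some piece was created. By rule 1, the step on that piece was a 2-step. It was not special, since the only deficient vertex in a special step is removed by that step. Each creation accounts for at most three vertices, so
$$\sum_{\text{generic 2-steps}}|U|\le3r .$$
By (5.3), at most $2r$ of the 3-steps have $|U|=1$.

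The steps form a rooted tree. A step without children is of one of three kinds.

* It is a generic 2-step.
* It is a special step on a loop. The two ends of the loop have different momenta, so the loop carries a mark.
* It is a 3-step on two vertices joined by three lines. Since $S$ has no melon, either one of these lines is marked or one of the two vertices is nonresonant.

So the tree has at most $r+2s+q$ leaves. In particular $r+s+q\ge1$. The steps with two or more children have at most $2(r+2s+q)$ children in total.

Call a step *ordinary* if it has exactly one child and is either special or a 3-step with $|U|=2$. We have shown that the other steps number $O(r+s+q)$, and that together they remove $O(r+s+q)$ vertices and have $O(r+s+q)$ children. A step deletes at most $1+|U|+\#\text{children}$ lines. Hence all but $O(r+s+q)$ lines of $S'$ are deleted in an ordinary step whose child also undergoes an ordinary step.

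**5. The numbering.** In an ordinary 3-step, the dead vertex has $o=3$ and the child has $o=2$. So $U$ consists of two partners, each joined to the child by one line. Since $v$ is paired, rule 3 was in force, and all deficient vertices of the piece were paired. In an ordinary special step, two lines join $v$ to the child, and there was no other deficient vertex. In both cases exactly two lines lead from $U$ to the child $P'$.

Suppose that the step on $P'$ is also ordinary, with removed set $U'$. We claim that both lines end in $U'$.

If that step is special, then $P'$ has only one deficient vertex, and the claim is clear. Otherwise all deficient vertices of $P'$ have degree 3 and are paired. So the two lines end at distinct vertices $v',v''$, which previously had degree 4. The other deficient vertices of $P'$ were already paired among themselves. Hence $v'$ and $v''$ are partners. Rule 3 selects one of them, and $U'=\{v',v''\}$. This proves the claim.

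Now list the sets $U$ in depth-first order, omit the root, and put the split vertices last. By the claim and part 4, all but $O(r+s+q)$ lines of $S'$ join vertices whose numbers differ by at most 3. At most $4s$ lines of $S$ meet a split vertex. Thus $\ell(S)\lesssim r+s+q$, and (5.1) is proved. ∎

## 6. Summing the skeletons

For a fixed assignment, let $I$ be the time integral in $A_S$, without the factor $L^{(1-d)n}$. Let $\Pi$ be the product of the weights $w$ over the $C$-lines. We bound $I$ in two ways.

**Lemma 8 (time ordering).** *For every integer $j\ge1$,*
$$|I|\le K^n\,\Pi\,V,\qquad V=j^{-n/13+j(\ell(S)+2)},$$
*where $K$ does not depend on $j$.*

*Proof.* The integrand is at most $K^n\Pi$, and it vanishes unless the times are ordered along the $G$-lines. Take an optimal numbering and discard the long lines. The $G$-lines between vertices now form at most $\ell+2$ rooted trees, where $\ell=\ell(S)$. The volume of the ordered region is $T^n/\prod_vD_v$, where $D_v$ is the number of descendants of $v$, including $v$.

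At most $13j$ vertices lie within distance $2j$ of a given vertex. So at least $n-13j(\ell+2)$ vertices have depth at least $2j$. Each of them has $j+1$ ancestors at distances $j,\dots,2j$, and these ancestors have $D_v\ge j$. Each ancestor is counted at most $13j$ times. Hence at least $n/13-j(\ell+2)$ vertices have $D_v\ge j$. ∎

For $\epsilon\in\{0,1\}^n$ define, from the leaves upwards,
$$M_v=\mp m_v+\sum_{v'\text{ a child of }v}\epsilon_{v'}M_{v'},$$
where $\pm$ is the sign of $v$, and "child" now refers to the ternary trees.

**Lemma 9 (oscillation).** *We have*
$$|I|\le K^n\,\Pi\,J(m),\qquad J(m)=\sum_\epsilon\prod_v\langle\lambda M_v\rangle^{-1}.$$

*Proof.* Give $BV[0,T]$ the algebra norm $\sup|f|+\operatorname{Var}f$. The operator $G^0$ maps finite measures to $BV$ with norm at most 3, uniformly in $\gamma_k\ge0$. Let $f\in BV$ be extended by zero to negative times. For real $\omega\neq0$, integration by parts gives
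$$G^0(e^{i\omega\,\cdot}f)=(\gamma_k+i\omega)^{-1}\big[e^{i\omega\,\cdot}f-G^0(e^{i\omega\,\cdot}\,df)\big].$$
Moreover $G^i=G^0+G^0(\Sigma^i+\Sigma^iG^i\Sigma^i)G^0$, and the middle kernel is bounded. Hence, for all real $\omega$,
$$G^i(e^{i\omega\,\cdot}f)=e^{i\omega\,\cdot}f_1+f_0,\qquad\|f_0\|_{BV}+\|f_1\|_{BV}\lesssim\langle\omega\rangle^{-1}\|f\|_{BV}.\tag{6.1}$$

The functions $G^i(\cdot,s)$ and $e(z,\cdot)$ are uniformly bounded in $BV$. By (3.2), $C^{ij}_k(t,t')$ is an integral of $G^i_k(t,s)G^j_k(t',s')$ against a measure in $(s,s')$ of total variation $O(w_k)$. Fix $(s,s')$ for every $C$-line. Each vertex then carries $e^{\mp i\lambda m_vt_v}$ times a function of $t_v$ that is bounded in $BV$. Integrate from the leaves upwards using (6.1). The variable $\epsilon_v$ records which of its two terms is taken at $v$. ∎

*End of the proof of Proposition 6.* The momentum $k$ is a signed sum of at most $2n+1$ momenta of $C$-lines. So
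$$\Pi\le K^n\langle k\rangle^{1-5d}\prod_{C\text{-lines}}\langle k_e\rangle^{-d-1},$$
where $k_e$ is the momentum of the line $e$. Localize all momenta to unit cubes. Given the cubes of the $C$-lines, those of the $G$-lines can be chosen in $K^n$ ways. Thus the sum over cubes costs only $K^n$.

Fix the cubes. Each $m_v$ then takes $O(L^{2d})$ values. Choose $\vartheta>0$ with $4d\vartheta\le\eta(1-2\vartheta)$. For any integer $m'$,
$$\sum_{m_v}\langle\lambda(m_v+m')\rangle^{-(1-2\vartheta)}\lesssim1+\lambda^{-(1-2\vartheta)}L^{4d\vartheta}\lesssim1 .$$
If $m_v\ne0$, then $M_v\ne0$ or $M_{v'}\neq0$ for a child $v'$ of $v$. So at least $q/2$ of the $M_v$ are nonzero. Summing over the $m_v$ successively, parents before children, we obtain
$$\sum_m\min(V,J(m))\le V^\vartheta\sum_mJ(m)^{1-\vartheta}\le K^nV^\vartheta\lambda^{-\vartheta q/2}.$$
Combining this with Proposition 7 gives, for some $c_1>0$,
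$$|A_S|\le K^n\langle k\rangle^{1-5d}\,V^\vartheta\,L^{-c_1(1+\ell(S))}.$$

There are at most $K^n(4n)^\ell$ skeletons with $n$ vertices and $\ell(S)=\ell$. Indeed, for each half-edge we record its nearby other end, or that it is external, or that it is long. Together with the signs and types, this gives $K^n$ choices. We then pair the $2\ell$ long half-edges. Therefore
$$|H_k|\le\langle k\rangle^{1-5d}L^{-c_1}j^{2j\vartheta}\sum_{n\ge1}\big(Kj^{-\vartheta/13}\big)^n\sum_{\ell\ge0}\big(8Nj^{j\vartheta}L^{-c_1}\big)^\ell .$$
Choose $j$ so that the first ratio is at most $\frac12$. The second ratio is then at most $\frac12$ for large $L$. ∎

## 7. From the series to the solution

Put $u=\sum_{n\le N}a^{(n)}$, without a kick.

**Proposition 10.** *For every $A$, the solution $a$ exists on $[0,T]$ with probability $1-O(L^{-A})$, and*
$$\sup_{k,\ t\le T}\|a_k(t)-u_k(t)\|_{L^2(\Omega)}=O(L^{-A}).$$

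*Proof.* Write $\|f\|=\sum|f_k|$ and $\|f\|_*=\sum\langle k\rangle^d|f_k|$. The trilinear map $\mathcal N_t$ is bounded in both norms, uniformly in $L$. Fix $R_1\in(1,R)$ and $p\in(2,3]$ with $(p-1)R_1<R$. The number $R_1^{-N}$ is smaller than every power of $L^{-1}$, so we can afford polynomial losses. Exponents written $O(1)$ may depend on $A$.

**1. Size and residual.** Let
$$X(t)=\sum_{n\le N}R_1^n\|a^{(n)}(t)\|_*.$$
A Gaussian polynomial $f$ of degree at most $2n+1$ satisfies $\|f\|_{L^p}\le(p-1)^{n+1/2}\|f\|_{L^2}$, by hypercontractivity [Jan, Chapter 5]. So (4.3) gives $\|X(t)\|_{L^p(\Omega)}\lesssim L^d$. By (4.2),
$$X(t)\le Y(t):=1+\sup_{s\le T}\|a^{(0)}(s)\|_*+K\int_0^tX^3\,ds .$$
Hence $(Y^{p-2})'\lesssim X^p$, and with (4.1) we get $\mathbb E\,Y(T)^{p-2}\lesssim L^{dp}$. Outside an event of probability $O(L^{-A})$ we therefore have $\sup X\le M$, where $M\ge L$ is a fixed power of $L$.

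The residual
$$\rho=i\varepsilon\mathcal N(u,u,u)-(\partial_t+\gamma)(u-a^{(0)})$$
is the sum of the coefficients of degree greater than $N$ in $ie(z)\mathcal N(u(z),u(z),u(z))$, where $u(z)=\sum_{n\le N}z^na^{(n)}$. So $\|\rho\|\lesssim R_1^{-N}M^3$.

**2. The linearized equation.** Let
$$\mathcal Lv=i\varepsilon\big[2\mathcal N(v,u,u)+\mathcal N(u,u,v)\big].$$
We claim that, outside a further event of probability $O(L^{-A})$, the problem
$$(\partial_t+\gamma-\mathcal L)v=f,\qquad v(0)=0$$
has a real-linear solution operator $\mathcal S:L^\infty_t\ell^1\to C_t\ell^1$ of norm $L^{O(1)}$.

For $k_0\in\Lambda$, $s\in[0,T]$ and $\zeta\in\{1,i\}$, we construct a function $v=v_{k_0,s,\zeta}$ on $[s,T]$ with $v(s)=\zeta1_{k_0}$. With the error $E=(\partial_t+\gamma-\mathcal L)v$, it will satisfy, uniformly in $t$,
$$\int_0^t\sup_{k_0,\zeta}\|v(t)\|\,ds\le L^{O(1)},\qquad\int_0^t\sup_{k_0,\zeta}\|E(t)\|\,ds=o(1).\tag{7.1}$$
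Superposing these functions with the coefficients $\operatorname{Re}f_{k_0}(s)$ and $\operatorname{Im}f_{k_0}(s)$ gives a right inverse up to an operator of norm $o(1)$ on $L^\infty_t\ell^1$. A Neumann series then proves the claim.

Let $D$ be a sufficiently large fixed power of $M$.

*Modes $|k_0|\le D$.* Apply a kick at $(k_0,s)$. Let $v^{(n)}$ be the derivative of the kicked $a^{(n)}$ with respect to $\xi$, at $\xi=0$ and in the direction $\zeta$, divided by $\sigma w_{k_0}^{1/2}$.

A polynomial $P$ on $\mathbb R^2$ satisfies $|\nabla P(0)|^2\lesssim(1+\deg P)^K\,\mathbb E|P(\xi)|^2$, as one sees by expanding it in Legendre polynomials on $[-1,1]^2$. Apply this conditionally on the other Gaussians, and use (4.3) with the kick. We find that
$$W(t)=\sum_{n\le N}R_1^n\|v^{(n)}(t)\|$$
satisfies $\mathbb E\,W(t)\le L^{O(1)}$, uniformly in $k_0,s,t$.

The $v^{(n)}$ solve the linearization of (4.2) at the unkicked series. So on the event $\sup X\le M$ we have
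$$W(t)\le1+KM^2\int_s^TW,$$
and $v=\sum_{n\le N}v^{(n)}$ has error $\|E\|\lesssim R_1^{-N}M^2W$. There are $L^{O(1)}$ modes with $|k_0|\le D$. Markov's inequality for $\sum_{k_0,\zeta}\iint W\,dt\,ds$ now gives (7.1) for these modes.

*Modes $|k_0|>D$, case (D).* Take $v=e^{-\gamma_{k_0}(t-s)}\zeta1_{k_0}$. The second integral in (7.1) is $O(M^2D^{-c})$.

*Modes $|k_0|>D$, case (H).* The operator $\mathcal B=2\varepsilon\mathcal N(\cdot,u,u)$ is self-adjoint on $\ell^2$. Its entries are dominated by a convolution kernel with $\|\cdot\|_*$-norm $O(M^2)$. Let $\partial_tv_0=i\mathcal Bv_0$, with $v_0(s)=\zeta1_{k_0}$. Then $\|v_0\|_{\ell^2}=1$. Commuting $\mathcal B$ with the weights gives
$$\frac d{dt}\|\langle k-k_0\rangle^jv_0\|_{\ell^2}\lesssim M^2\|\langle k-k_0\rangle^{j-1}v_0\|_{\ell^2}\qquad(1\le j\le d).$$
By Cauchy–Schwarz, $\|\langle k-k_0\rangle v_0\|\lesssim L^{d/2}M^{2d}$.

Put $v_1(t)=i\varepsilon\int_s^t\mathcal N(u,u,v_0)$. The terms in which one of $|k_1|,|k_2|,|k_3-k_0|$ exceeds $D/4$ contribute at most $M^K/D$ to $\|v_1\|$, by the weighted bounds. In the other terms,
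$$|k_3|^2+|k|^2-|k_1|^2-|k_2|^2\ge D^2/4.$$
These terms are absent if $\nu=0$. If $\nu>0$, they oscillate with frequency at least $D^2/4$. Since $\|\partial_tu\|+\|\partial_tv_0\|\le M^K$, integration by parts bounds them by $M^K/D$ as well. Here $K$ does not depend on $D$.

The function $v=v_0+v_1$ has error $E=-\mathcal Lv_1$, and (7.1) follows.

**3. Conclusion.** The function $u+v$ solves (1.2) if
$$v=\mathcal S\big[\rho+i\varepsilon\big(\mathcal N(v,v,u)+2\mathcal N(u,v,v)+\mathcal N(v,v,v)\big)\big].$$
For large $L$, the right side is a contraction of the ball of radius $R_1^{-N/2}$ in $C_t\ell^1$. So with probability $1-O(L^{-A})$ the solution exists on $[0,T]$ and $\|a-u\|\le R_1^{-N/2}$. On the exceptional event use Hölder's inequality, (1.3) and $\|X(t)\|_{L^p}\lesssim L^d$. Since $A$ is arbitrary, the proposition follows. ∎

## 8. Proofs of the main results

### Proof of Theorem 1

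Part (i) is contained in Proposition 10.

By Proposition 6, $\mathbb E\,u_k(t)\overline{u_k(t')}$ is the sum of the Taylor coefficients of $C^{12}+H$ with $n_1,n_2\le N$. By Cauchy's estimate, this sum differs by $O(R^{-N})$ from the value at $z_1=z_2=1$. By Lemma 5 and the bound on $H$, that value is $C_k(t,t')+o(1)$, uniformly. Proposition 10 now gives (ii).

For (iii), by Proposition 10 it suffices to show that the joint moments of the $u_k(t)$ and their conjugates converge to the Gaussian ones. Expand such a moment as in Section 4, with one tree and one variable $z_i$ for each factor. A resummed line involves at most two trees, so it is still given by Lemma 5.

Amplitudes factor over connected components, and each component has equally many external slots of each sign. A component with two external slots vanishes unless their momenta agree. By (ii), these components produce Wick's formula in the limit. It remains to show that connected skeletons with $2p\ge4$ external slots contribute $o(1)$.

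We first check Proposition 7 for them, with $c$ depending on $p$. Join $p-1$ pairs of external lines of opposite signs into marked lines with known jumps, and merge the last pair into the root. The proof in Section 5, with these $p-1$ extra marks, bounds the number of assignments by
$$K^nL^{(d-1)n-(c\ell(S)-q-p)/d}.$$

Alternatively, delete all external lines and all bridges, and explore without splitting. The cycle rank is $n-p+1\le n-1$. A $j$-step at a vertex of any type has $O(L^{(d-1)(j-1)})$ choices. This gives the bound $K^nL^{(d-1)(n-1)}$.

The geometric mean of the two bounds, with weights $1/p$ and $1-1/p$, is at most $K^nL^{(d-1)n-(1+c\ell(S)/p-q)/d}$. Together with the second bound, this is the required form of Proposition 7.

Section 6 now applies, with $n\le2pN$ and with $\ell+2p$ trees in Lemma 8. It bounds the sum of these skeletons by $O(L^{-c})$ on the polydisc of radius $R$. Cauchy's estimate completes the proof. ∎

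### Proof of Corollary 2(a)

For $\varepsilon\le\varepsilon_T$ take $e=\varepsilon z$ in Lemma 5. All the preceding constants are then independent of $\varepsilon$, and $\mathcal A=a^{(0)}+a^{(1)}+a^{(2)}$. By homogeneity and (4.3) at $\varepsilon=\varepsilon_T$,
$$\|a^{(n)}_k(t)\|_{L^2(\Omega)}\lesssim(\varepsilon/2\varepsilon_T)^n\qquad(n\le N,\ L\text{ large}).\tag{8.1}$$
If $L\ge\varepsilon^{-1/(18d)}$, the claim follows from (8.1) and Proposition 10 with $A=54d$.

Let $L<\varepsilon^{-1/(18d)}$. By (4.1), we have $Y=\sup_t\|a^{(0)}\|\le\varepsilon^{-1/9}$ outside an event whose probability is smaller than every power of $\varepsilon$. That event is negligible, by (1.3) and (4.1). Off it, the Picard series converges in $\ell^1$, with $\|a^{(n)}\|\le(K\varepsilon)^nY^{2n+1}$. Its terms with $n\ge4$ sum to $O(\varepsilon^4Y^9)=O(\varepsilon^3)$. Finally, $\|a_k^{(3)}\|_{L^2}\lesssim\varepsilon^3$, by (8.1) for large $L$ and by (4.1) for bounded $L$. ∎

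### Proof of Corollary 2(b)

On a fixed time interval, $C$, $\Phi$ and $\mathfrak z$ are analytic in $\varepsilon^2$ near zero. Denote their coefficients of $\varepsilon^{2j}$ by the superscript $[j]$.

On the resonant set, $|k|^2=|k_1|^2+|k_2|^2-|k_3|^2$. So if $|k|>\sqrt2$, the points $k_1,k_2,k_3$ cannot all lie in the unit ball. For such $k$, both $C_k$ and $\mathfrak z_k$ are therefore $O(\varepsilon^4)$, and
$$C_k^{[2]}=G^0\Phi_k^{[2]}G^{0\top},\qquad\Phi^{[2]}=2Q(C^{[1]},C^{[0]},C^{[0]})+Q(C^{[0]},C^{[0]},C^{[1]}).\tag{8.2}$$
Here $C^{[1]}$ is evaluated only at points $l$ with $|l|\ge1$. At such points $b_l=0$, so
$$C_l^{[1]}=G^0\Phi_l^{[1]}G^{0\top},\qquad\Phi^{[1]}=Q(C^{[0]},C^{[0]},C^{[0]}).$$

Evaluate these kernels at $(t+\tau,t)$ and let $t\to\infty$. The limits exist by dominated convergence, and we write them as even functions of $\tau$. We have $C_l^{[0]}(\tau)=b_l^2\gamma_l^{-1}e^{-\gamma_l|\tau|}$. For $|l|\ge1$ and $\tau\ge0$,
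$$C_l^{[1]}(\tau)=\int_{-\infty}^\tau\!\int_{-\infty}^0e^{-\gamma_l(\tau-s-s')}\Phi_l^{[1]}(s-s')\,ds'\,ds\ \ge\ e^{-\gamma_l\tau}C_l^{[1]}(0).\tag{8.3}$$
The inequality is strict if $\tau>0$ and $|l|<\sqrt2$. Indeed, $l$ is then the sum of two orthogonal vectors in the open unit ball. Taking these as $k_1,k_2$, with $k_3=0$, shows that $\Phi_l^{[1]}>0$.

At equal times,
$$C_l^{[1]}(0)=\gamma_l^{-1}\!\int_0^\infty\! e^{-\gamma_l\tau}\Phi_l^{[1]}(\tau)\,d\tau,\qquad C_k^{[2]}(0)=\gamma_k^{-1}\!\int_0^\infty\! e^{-\gamma_k\tau}\Phi_k^{[2]}(\tau)\,d\tau.\tag{8.4}$$

In (1.4), only the term with $Z^4$ contributes to $\mathfrak z_l^{[1]}$ and $\mathfrak z_k^{[2]}$, and
$$Z^4\to\int_0^\infty e^{-(\gamma_1+\gamma_2+\gamma_3+\gamma_k)\tau}d\tau\qquad(t\to\infty).$$
Hence $\mathfrak z_l^{[1]}(t)\to C_l^{[1]}(0)$. Moreover, the limit of $\mathfrak z^{[2]}_k(t)$ is given by (8.2) and (8.4), with $C_l^{[1]}(\tau)$ replaced by the right side of (8.3).

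All integrands are nonnegative. Since $2<|k|^2<3$, we can write $k=k_1+k_2$ with $k_1\perp k_2$, $1<|k_1|<\sqrt2$ and $|k_2|<1$. Near this resonant configuration, which has $k_3=0$, the replacement strictly decreases the integrand. Therefore
$$\lim_{t\to\infty}\big(C_k^{[2]}(t,t)-\mathfrak z^{[2]}_k(t)\big)>0,$$
which proves (b). By Theorem 1, $C_k(t,t)$ is the limit of the energy spectrum, so conjecture 2 fails. ∎
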